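\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\av}{\mathcal A}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathcal D}
\newcommand{\sd}{\mathsf d}
\newcommand{\gE}{g_{\rm Eucl}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\vol}{vol}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=2em}
\title[Knotted energy minimizers]{Energy-minimizing counterexamples to Grad's conjecture of any knot type}
\author{Claude}
\date{Autonomous unpublished manuscript}

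\begin{document}
\begin{abstract}
We show that Grad's conjecture fails, in every knot type, even among global minimizers of the energy. Near any closed curve we construct a solid torus carrying a magnetohydrostatic equilibrium with nonvanishing field and nested pressure tori. This equilibrium is the unique minimizer of the Kruskal--Kulsrud energy among all its ideal rearrangements, however large, and the energy excess controls the squared $L^2$ distance to it. The rotational transform, measured in the Seifert framing, can be any real constant, and the minimizer is then $C^\infty$. It can also be any smooth function of the enclosed volume, and the minimizer then has any prescribed finite regularity. The proof combines a nonlinear energy inequality with a control argument that creates a magnetic well of arbitrary depth.
\end{abstract}
\maketitle

\section{Introduction}

Grad~\cite{Grad} conjectured that smooth magnetic equilibria with nested pressure surfaces occur in families only when they are symmetric. In the precise version of~\cite{CDG}, the symmetry must be axial, helical or a reflection in a plane.

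This is now known to be false. G\'omez-Serrano, Liehr and Taylor~\cite{GSLT} found smooth families with cyclic symmetry group, and Landreman~\cite{La} found explicit analytic families. Further analytic examples appear in~\cite{ICLT,IJLCT,LS}, and those of~\cite{IJLCT} include torus knots. Nilsson, Wahl\'en and Weber~\cite{NWW} treat periodic slabs with a prescribed wall. The work closest to ours is that of Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP}. For each knot type and each $\kappa>0$, they obtain a $C^\infty$ equilibrium with nonvanishing field and nested pressure tori, on which the flow is linear of slope~$\kappa$ relative to a longitude chosen by the construction. They also obtain equilibria of finite regularity whose slope varies slightly.

These results produce critical points of the energy. The variational principle of Kruskal and Kulsrud~\cite{KK} and the relaxation program of Arnold~\cite{Ar} and Moffatt~\cite{Mo} ask instead for \emph{minimizers} with a given magnetic topology. Without symmetry, these are generally expected to carry current sheets. The smooth nonsymmetric minimizers on solid tori that we know of are force-free, so their pressure is constant. Examples are the Beltrami fields in~\cite{Ar} and the explicit fields with nested invariant tori in~\cite{SBKB}. Our goal is to construct global minimizers with nested pressure tori of every knot type.

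An equilibrium in a bounded domain $\Omega\subset\R^3$ is a solution of
\begin{equation}\label{mhs}
\Div B=0,\qquad (\curl B)\times B=\nabla P\quad\text{in }\Omega,\qquad B\cdot n=0\quad\text{on }\partial\Omega .
\end{equation}
Let $\mathcal G(\Omega)$ be the set of $C^2$ diffeomorphisms of $\overline\Omega$ isotopic to the identity. They need not preserve volume or fix the boundary pointwise. Each $\varphi\in\mathcal G(\Omega)$ transports the magnetic flux and the pressure, giving
\[
B_\varphi=\frac{D\varphi\,B}{\det D\varphi}\circ\varphi^{-1},\qquad P_\varphi=P\circ\varphi^{-1}.
\]
Equilibria are the critical points, under these rearrangements, of the Kruskal--Kulsrud energy
\[
W(B,P)=\int_\Omega\Big(\tfrac12|B|^2-P\Big).
\]

\begin{theorem}\label{main}
Let $\Gamma\subset\R^3$ be a smooth closed embedded curve, $\iota:[0,\infty)\to\R$ a smooth function, and $k\ge2$ an integer. If $\iota$ is constant, we also allow $k=\infty$. Then there are a solid torus $\Omega$ of class $C^{k+1}$ and a solution $(B,P)\in C^k(\overline\Omega)$ of~\eqref{mhs}, with $B$ nowhere zero on $\overline\Omega$, such that:
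\begin{enumerate}
\item $P>0$ in $\Omega$ and $P=0$ on $\partial\Omega$. The critical set of $P$ is a core curve of $\Omega$, along which the normal Hessian is negative definite, and the other levels are nested tori. This curve is isotopic to $\Gamma$ and can be taken arbitrarily $C^k$-close to it.
\item On the pressure torus enclosing volume $v$, the field is $C^k$-conjugate, without change of time, to
\[
\omega(v)\big(\partial_t+\iota(v)\,\partial_\theta\big),\qquad \omega(v)>0 .
\]
The $\theta$-circles are meridians, and the $t$-circles are longitudes with zero linking number with the core.
\item There is $c>0$ such that, for every $\varphi\in\mathcal G(\Omega)$,
\begin{equation}\label{gap}
W(B_\varphi,P_\varphi)-W(B,P)\ge c\big(\|B_\varphi-B\|_{L^2}^2+\|P_\varphi-P\|_{L^2}^2\big).
\end{equation}
\end{enumerate}
\end{theorem}

Taking $\iota=1/\kappa$ in (i) and (ii) gives \cite[Theorem~1.1]{EPP}. Here the framing is prescribed, $\iota=0$ is allowed, and the axis follows a given curve. The main improvement is (iii). It involves no smallness assumption on $\varphi$ or its derivatives, so it does not follow from positivity of the second variation, which is the usual notion of stability~\cite{BFKK}. It also holds with shear, when rational and irrational tori coexist.

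\begin{corollary}\label{cor1}
The equilibria of Theorem~\ref{main} have the following properties.
\begin{enumerate}
\item $B$ is the unique minimizer of $\int|B_\varphi|^2$ over volume-preserving $\varphi\in\mathcal G(\Omega)$, and every minimizing sequence of fields converges to $B$ in $L^2$.
\item Let $(U(t),B(t))$ be a $C^2$ solution of the incompressible nonresistive MHD equations in $\Omega$, either ideal with $U\cdot n=0$ or viscous with $U=0$ on $\partial\Omega$. If $B(0)$ belongs to the class in \textnormal{(i)}, then, as long as the solution exists,
\[
\tfrac12\|U(t)\|_{L^2}^2+c\|B(t)-B\|_{L^2}^2\le\tfrac12\big(\|U(0)\|_{L^2}^2+\|B(0)\|_{L^2}^2-\|B\|_{L^2}^2\big).
\]
\item For every adiabatic index $q>1$, the compressible energy
\[
\int_\Omega\Big(\tfrac12|B_\varphi|^2+\tfrac1{q-1}\big(P(\det D\varphi)^{-q}\big)\circ\varphi^{-1}\Big)
\]
attains its minimum over $\mathcal G(\Omega)$ at the identity.
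\end{enumerate}
\end{corollary}

Following~\cite{EPP}, call two equilibria equivalent if a similarity carries one domain to the other and one field to a constant multiple of the other. The next statement shows that our minimizers do contradict Grad's conjecture.

\begin{corollary}\label{cor2}
For every knot type and every constant $\iota$, there is a smooth one-parameter family of pairwise inequivalent $C^\infty$ equilibria as in Theorem~\ref{main}. None of them is preserved, even up to the sign of $B$, by a Euclidean isometry other than the identity.
\end{corollary}

\begin{remark}
As in~\cite{EPP}, the domain is thin and is part of the construction, so only the values of $\iota$ near $v=0$ are used. We do not obtain $C^\infty$ regularity when $\iota$ is nonconstant, and we do not know whether it can be achieved in every knot type.
\end{remark}

Section~\ref{ideas} outlines the proof. Section~\ref{ref} constructs a reference equilibrium for a metric that is Euclidean to infinite order along $\Gamma$. Sections~\ref{nonlin} and~\ref{lin} show that it persists when the metric is perturbed. The energy inequality is proved in Section~\ref{energy}. Section~\ref{proof} completes the argument for constant~$\iota$, and Section~\ref{shear} for general~$\iota$.

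\section{Ideas of the proof}\label{ideas}

\noindent\emph{The source torus.} As in~\cite{EPP}, we work in Hamada coordinates~\cite{Ha}, keeping the field and the volume form fixed and varying the map into space. Rescale so that $\Gamma$ has length $2\pi$. Let $\T=\R/2\pi\mathbb Z$, let $J$ be the rotation of $\R^2$ by $\pi/2$, and put $R_a=e^{aJ}$. On $\TT_r=\{y\in\R^2:|y|\le r\}\times\T$, with coordinates $(y,t)$ and polar angle $\theta=\arg y$, set
\begin{gather*}
\rho=\tfrac12|y|^2,\qquad \mu=dy_1\wedge dy_2\wedge dt,\qquad X=\partial_\theta=Jy\cdot\partial_y,\\
V=\partial_t+\iota(\rho)X,\qquad b=\omega(\rho)V,\qquad \sigma=i_b\mu=\omega\,(dy_1\wedge dy_2-\iota\,d\rho\wedge dt).
\end{gather*}
Here $\omega>0$, and $\iota(\rho)$ now stands for the prescribed transform at volume $4\pi^2\rho$. Primes on radial functions denote $d/d\rho$.

Write $Gb$ for the one-form $G(b,\cdot)$. We call a metric $G$ on $\TT_r$ \emph{balanced} if, for some radial functions $\alpha$ and $\gamma$,
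\begin{equation}\label{bal}
\vol_G=\mu,\qquad d(Gb)=\alpha(\rho)\,\sigma+\gamma(\rho)\,d\rho\wedge dt .
\end{equation}
The current is then $\alpha b-\gamma X$, and the Lorentz force is $i_b\,d(Gb)=-\gamma\omega\,d\rho$. So $b$ is an equilibrium for $G$, with pressure $p(\rho)$ given by $p'=-\gamma\omega$.

\medskip\noindent\emph{The well condition.} Both existence and minimality rest on the inequality
\begin{equation}\label{well}
0<\gamma\,|dt|_G^2<\omega' .
\end{equation}
The condition $\omega'>0$ is the classical magnetic well. For equilibria without net toroidal current, \eqref{well} is a sufficient condition for linear stability of the kind found by Solov'ev~\cite{So} and Lortz, Rebhan and Spies~\cite{LRS}. We show that on thin tubes it implies~\eqref{gap}, whatever the current and the shear. The argument belongs to the energy--Casimir method~\cite{HMRW}. The invariants of the rearrangement turn the first-order part of the energy difference into an exact expression that is quadratic in the changes of $b$ and~$\rho$. No derivative of $\varphi$ is left in the remainders.

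\medskip\noindent\emph{Creating the well.} We first solve the equations as power series in the distance to $\Gamma$, in the tradition of Mercier~\cite{Me}. At each order a harmonic polynomial is free. Using such freedom to remove resonances is a familiar idea in stellarator theory~\cite{CH,We}. We let the elliptical cross-section retrace its own shape over a short arc where $\Gamma$ is curved. The harmonic polynomials supported on that arc then control the whole jet of the return map and of the return time. Thus $\iota$ and $\omega$ can be prescribed with no arithmetic condition, and $\omega'(0)$ can be as large as we like.

\medskip\noindent\emph{From the series to an exact solution.} The series gives an exact equilibrium for a metric $G_0$ that is Euclidean to infinite order along $\Gamma$. Making $G_0$ exactly Euclidean on a very thin tube is a $C^\infty$-small perturbation. By~\eqref{well} the linearized problem is coercive, so the equilibrium survives. We then restrict it to the Euclidean region.

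\section{The reference equilibrium and the adapted coordinates}\label{ref}

A tensor is called \emph{flat} if it vanishes to infinite order on the axis.

\begin{proposition}\label{propref}
Let $\omega=1+K\rho$ with $K$ large enough. For small $r$ there are an orientation-preserving embedding $\Phi_0:\TT_{2r}\to\R^3$ and a smooth metric $G_0$ on $\TT_{2r}$ such that:
\begin{enumerate}
\item $\Phi_0$ maps the axis onto $\Gamma$, and the other circles $y=\mathrm{const}$ to curves having zero linking number with $\Gamma$;
\item $G_0-\Phi_0^*\gE$ is flat;
\item $G_0$ is balanced with $\alpha=0$ and $\gamma=1$, and $|dt|^2_{G_0}<K$.
\end{enumerate}
\end{proposition}

Parametrize $\Gamma$ by arclength $s\in\R$, and let $N_1,N_2$ be a parallel orthonormal normal frame with $(N_1,N_2,\dot\Gamma)$ positive. Put $\mathbf k_i=\ddot\Gamma\cdot N_i$. In the coordinates $\Gamma(s)+x_1N_1+x_2N_2$,
\[
\gE=|dx|^2+h^2ds^2,\qquad h=1-\mathbf k(s)\cdot x .
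\]
Choose $\vartheta\in\R$ so that the curves $x=R_{\vartheta s/2\pi}x_0$, with $x_0\neq0$ small, are closed and have zero linking number with $\Gamma$. Functions near $\Gamma$ are then functions of $(x,s)$ invariant under $T(x,s)=(R_\vartheta x,s+2\pi)$. Let $\iota_0=\iota(0)$, and let $\mathcal P_n$ be the space of real homogeneous polynomials of degree $n$ on $\R^2$.

We begin with the linear part of the field.

\begin{lemma}\label{lemA}
There is a smooth $A:\R\to GL_2^+(\R)$, with $\dot AA^{-1}$ symmetric, such that $A$ and the functions
\[
\tau_0(s)=\int_0^s\det A,\qquad L(s)=-2\int_0^s(\det A)\,A^{\mathsf T}\mathbf k
\]
have the following properties.
\begin{enumerate}
\item $A(s+2\pi)=R_\vartheta A(s)R_{2\pi\iota_0}$, $\tau_0(2\pi)=2\pi$ and $L(2\pi)=0$.
\item The loop $s\mapsto R_{-\vartheta s/2\pi}A(s)R_{-\iota_0\tau_0(s)}$ is contractible.
\item There is an open interval $I\subset(0,2\pi)$ with the following property. For $F\in C_c^\infty(I,\mathbb C)$ let $H(z,s)=\operatorname{Re}\big(F(s)(x_1+ix_2)^n\big)$, where $x=A(s)z$. For every $n\ge3$, the map
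\[
F\longmapsto\Big(\int H\,ds,\ \int L\cdot J\nabla_zH\,ds\Big)
\]
is onto $\mathcal P_n\times\mathcal P_{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $A=\lambda U$ with $\lambda>0$ periodic and $U\in SL_2(\R)$. Symmetric traceless matrices generate the Lie algebra of $SL_2(\R)$, so their exponentials generate its universal cover. By concatenating arcs $\exp(\chi(s)S)U_0$ with $S$ symmetric and traceless, we can therefore build a smooth path $U$ with $\dot UU^{-1}$ symmetric that passes through prescribed points of the universal cover at finitely many prescribed times.

Since $\Gamma$ is closed, there are distinct $s_0,\dots,s_3\in(0,2\pi)$ at which $\mathbf k\ne0$. We require that:
\begin{itemize}
\item $U=\Id$ near $0$, $U=R_{\vartheta+2\pi\iota_0}$ near $2\pi$, and $U$ is homotopic with fixed ends to $s\mapsto R_{(\vartheta+2\pi\iota_0)s/2\pi}$;
\item the vectors $U^{\mathsf T}\mathbf k$ at $s_1,s_2,s_3$ point towards the three cube roots of unity;
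\item $U(s_0+a)=\operatorname{diag}(e^{a^2},e^{-a^2})$ for $s_0+a$ in a small interval $I$ centered at $s_0$.
\end{itemize}
Extend $U$ to $\R$ by the first identity in (i). As $\lambda$ ranges over the positive periodic functions, the integrals $\int_0^{2\pi}\lambda^3U^{\mathsf T}\mathbf k$ form a convex cone. It is dense in $\R^2$ by the second requirement, so it is all of $\R^2$. Choose $\lambda$ for which the integral vanishes, and scale it so that $\int_0^{2\pi}\lambda^2=2\pi$. This proves (i) and (ii).

On $I$, the function $x_1+ix_2$ is a positive multiple of $z_1+mz_2$, where $m=ie^{-2a^2}$. Suppose that a pair of linear functionals $(\ell_1,\ell_2)$ annihilates the range of the map in (iii). Extend them complex-linearly and consider the polynomials
\[
q_1(m)=\ell_1\big((z_1+mz_2)^n\big),\qquad q_2(m)=\ell_2\big((z_1+mz_2)^{n-1}\big).
\]
Since $F$ is arbitrary,
\[
q_1(m)+n\,(L_2-mL_1)\,q_2(m)=0\qquad\text{on }I .
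\]
The points $s_0\pm a$ have the same $m$. Their values of $L$ differ for small $a\ne0$, because $\dot L(s_0)\neq0$. As $L$ is real and $m$ is not, subtracting the two equations gives $q_2(m)=0$, and then $q_1(m)=0$. This holds for infinitely many $m$, so $q_1=q_2=0$. The coefficients of these polynomials are nonzero multiples of the values of $\ell_1,\ell_2$ on monomials. Hence $\ell_1=\ell_2=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propref}]
We look for formal power series $u$, $\tau$, $y=(y_1,y_2)$ in $x$, with coefficients smooth in $s$, such that $du$, $\tau-s$ and $y$ are $T$-invariant. Put
\[
\rho=\tfrac12|y|^2,\qquad Y=R_{-\iota(\rho)\tau}\,y,\qquad B=\nabla u+\rho\nabla\tau .
\]
We want the following four series to vanish:
\[
e_1=\Div B,\qquad e_2=hB^s-\omega(\rho)\det\partial_xY,\qquad e_3=B\cdot\nabla Y,\qquad e_4=B\cdot\nabla\tau-\omega(\rho).
\]
We have $Y\circ T=R_{-2\pi\iota(\rho)}Y$, and this twist map preserves area. Hence $e_1,e_2,e_4$ are $T$-invariant, while $e_3\circ T=(R_{-2\pi\iota_0}+O(|x|^2))e_3$. We shall arrange inductively that
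\begin{equation}\label{Sn}
e_1,e_2=O(|x|^{n-1}),\qquad e_3,e_4=O(|x|^n).
\end{equation}

\emph{The case $n=2$.} Let $z=A(s)^{-1}x$ and $B_0=1/\det A$. Take
\[
u=\int_0^sB_0+\tfrac12B_0\,x\cdot\dot AA^{-1}x,\qquad y=R_{\iota_0\tau_0}z,\qquad\tau=\tau_0+L\cdot z .
\]
These have the required invariance by Lemma~\ref{lemA}(i), since $z\circ T=R_{-2\pi\iota_0}z$ and $L(s+2\pi)=R_{-2\pi\iota_0}L(s)$. Up to $O(|x|^2)$,
\[
B^x=B_0\dot AA^{-1}x,\qquad B^s=B_0(1+2\mathbf k\cdot x),\qquad Y=z .
\]
Then~\eqref{Sn} follows from $\dot B_0=-B_0\operatorname{tr}(\dot AA^{-1})$, $B_0\dot\tau_0=1$ and $B_0\dot L\cdot z=-2\mathbf k\cdot x$.

\emph{From $n-1$ to $n\ge3$.} Add to $u$ a homogeneous term $u_n$ of degree $n$. Add to $y$ and $\tau$ homogeneous terms $R_{\iota_0\tau_0}Y_{n-1}$ and $\tau_{n-1}$ of degree $n-1$. Then $Y$ changes by $Y_{n-1}$ and $B$ by $\nabla_xu_n$, up to $O(|x|^n)$. Write $[\,\cdot\,]_j$ for the part of degree $j$ of the old errors, and let $\partial_s$ act at fixed $z$. Condition~\eqref{Sn} becomes
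\begin{align}
\Delta_xu_n&=-[e_1]_{n-2},\label{i1}\\
B_0\Div_zY_{n-1}&=[e_2]_{n-2},\label{i2}\\
B_0\,\partial_sY_{n-1}+A^{-1}\nabla_xu_n&=-[e_3]_{n-1},\label{i3}\\
B_0\,\partial_s\tau_{n-1}+L\cdot A^{-1}\nabla_xu_n&=-[e_4]_{n-1}.\label{i4}
\end{align}
Solve~\eqref{i1} with a rotation-equivariant right inverse of $\Delta_x$, so that $u_n$ is $T$-invariant. Choose $Y_{n-1}$ at $s=0$ satisfying~\eqref{i2}, take $\tau_{n-1}=0$ there, and integrate~\eqref{i3} and~\eqref{i4} for all $s\in\R$.

Equation~\eqref{i2} then holds for all $s$. Indeed, let $Z=B^x/B^s$ for the new field. The estimates for the new $e_1$ and $e_3$ show that both $hB^s$ and $\omega(\rho)\det\partial_xY$ solve $\partial_sq+\Div_x(qZ)=O(|x|^{n-1})$, where now $x$ is held fixed. So does their difference. Since $Z$ vanishes at $x=0$, the difference is $O(|x|^{n-1})$ for all $s$, because this is so at $s=0$.

It remains to restore invariance. The pair $(R_{2\pi\iota_0}Y_{n-1}\circ T,\ \tau_{n-1}\circ T)$ also solves \eqref{i2}--\eqref{i4}. Its difference with $(Y_{n-1},\tau_{n-1})$ is therefore independent of $s$, and its first component is divergence-free. We can write this difference as $(J\nabla_zH_0,H_1)$ with $(H_0,H_1)\in\mathcal P_n\times\mathcal P_{n-1}$.

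Take $H$ as in Lemma~\ref{lemA}(iii), extended $T$-invariantly. It is harmonic in $x$, so $J\nabla_xH$ is the gradient of a harmonic polynomial. Adding that polynomial to $u_n$ preserves~\eqref{i1}. Since $AJA^{\mathsf T}=(\det A)J$, it changes $\partial_sY_{n-1}$ by $-J\nabla_zH$ and $\partial_s\tau_{n-1}$ by $-L\cdot J\nabla_zH$. Up to a sign and a fixed rotation of $z$, the pair $(H_0,H_1)$ thus changes by the image of $F$ in Lemma~\ref{lemA}(iii). We choose $F$ so that it vanishes. This completes the induction.

\emph{Conclusion.} The two-forms $i_B\vol$ and $\omega\,dY_1\wedge dY_2$ are annihilated by $B$ and agree on the planes $s=\mathrm{const}$, so they are equal as formal series. Taking the wedge product with $d\tau$ and using $e_4=0$ gives $\vol=dy_1\wedge dy_2\wedge d\tau$. In the coordinates $(y,t=\tau)$ we therefore have $\vol=\mu$ and $B=b$ formally.

By Borel's lemma, choose smooth $du,y,\tau$ with these Taylor series, and let $\Phi_0$ be the inverse of $(y,\tau)$ near $\Gamma$. Lemma~\ref{lemA}(ii) gives (i). Put $G=\Phi_0^*\gE$, $a=Gb$ and $a_0=\Phi_0^*du+\rho\,dt$. Both $a-a_0$ and $\vol_G-\mu$ are flat. Define
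\[
G_0=\frac{a_0\otimes a_0}{a_0(b)}+\varkappa\Big(G-\frac{a\otimes a}{a(b)}\Big),
\]
where the positive function $\varkappa$ is determined by $\vol_{G_0}=\mu$. Then $\varkappa-1$ is flat, which gives (ii). Moreover $G_0b=a_0$ and $da_0=d\rho\wedge dt$.

Finally, on the axis $|dt|^2_{G_0}=(\det A)^2+|A^{-\mathsf T}L|^2$, and this does not depend on $K$. Choose $K$ larger than its maximum, and then $r$ small.
\end{proof}

\section{The nonlinear problem}\label{nonlin}

The formulation in this section is that of~\cite[Section~4]{EPP}, with the ambient metric as an additional parameter. Divergence and curl refer to $\mu$, so that $i_{\curl a}\mu=da$ for a one-form $a$. Let $\av$ be the average over the flows of $X$ and $\partial_t$.

Every divergence-free field $j$ with $\av j=j$ has the form $\alpha(\rho)b-\gamma(\rho)X$, and the profiles depend linearly on $j$ with a fixed loss of derivatives~\cite[Lemma~4.1]{EPP}. Indeed, $d\rho(j)$ is constant and vanishes on the axis. The $y$-component $j^y$ is therefore a radial function times $X$, and that function equals $\frac12\int_0^1(\partial_1j^2-\partial_2j^1)(\sqrt a\,y)\,da$.

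Let $g$ be a metric on $\TT_{2r}$ close to $G_0$, let $\omega$ be close to $1+K\rho$, and let $\Phi:\TT_r\to\TT_{2r}$ be close to the inclusion, which we denote by $\Id$. Put $G=\Phi^*g$ and $\vol_G=\mathcal J\mu$. Then $G$ is balanced if and only if
\[
\mathcal F(\Phi,g,\omega):=\big(\mathcal J-1,\ (\Id-\av)\curl(Gb)\big)=0 .
\]
The map $\mathcal F$ is smooth tame in the sense of~\cite{Ham}, with values in
\[
\mathcal Y=\{(h,q)\in C^\infty(\TT_r)\times C^\infty(T\TT_r):\ \Div q=0,\ \av q=0\}.
\]
Write $\mathcal Kh=\big(\int_0^1a\,h(ay,t)\,da\big)\,y\cdot\partial_y$, so that $\Div\mathcal Kh=h$. The space $\mathcal Y$ is tame because $q\mapsto(\Id-\av)(q-\mathcal K\Div q)$ is a tame projection onto its second factor.

A variation $D\Phi\,\xi$ of the map changes $G$ by $\mathcal L_\xi G$, and hence changes $Gb$ by $\mathcal L_\xi(Gb)+G[b,\xi]$. Let $j=\av\curl(Gb)=\alpha b-\gamma X$. Taking the exterior derivative, we find
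\begin{equation}\label{linid}
D_\Phi\mathcal F\,[D\Phi\,\xi]=M\xi+\mathcal B(\mathcal F,\xi),
\end{equation}
where
\begin{align*}
M\xi&=\big(\Div\xi,\ (\Id-\av)\{\curl(G[b,\xi])-[j,\xi]+(\Div\xi)j\}\big),\\
\mathcal B((h,q),\xi)&=\big(\Div(h\xi),\ (\Id-\av)\{[\xi,q]+(\Div\xi)q\}\big).
\end{align*}
Both take values in $\mathcal Y$.

\begin{proposition}\label{persist}
Let $\iota$ be constant. There is a smooth tame map $(g,\omega)\mapsto\Phi$, defined near $(G_0,1+K\rho)$ and equal to $\Id$ at that point, such that $\Phi^*g$ is balanced.
\end{proposition}

\begin{proof}
We use Hamilton's theorem with quadratic error~\cite[Part~III, Theorem~3.3.1]{Ham}. It says the following. Let $\mathcal F(\Phi,\pi)$ be smooth tame and vanish at $(\Phi_*,\pi_*)$. Suppose that $D_\Phi\mathcal F\,Q\mathbf h=\mathbf h+\mathcal E(\mathcal F,\mathbf h)$, where $Q$ and $\mathcal E$ are smooth tame families of linear and bilinear maps, respectively. Then $\mathcal F=0$ has a smooth tame solution $\Phi(\pi)$ for $\pi$ near $\pi_*$. The iteration defining it starts from $\Phi_*$, so $\Phi(\pi_*)=\Phi_*$.

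By~\eqref{linid}, the hypothesis holds with $Q=D\Phi\circ\mathcal R$, where $\mathcal R$ is the right inverse of $M$ given by Proposition~\ref{inverse} below.
\end{proof}

\section{Right inverse of the linear operator}\label{lin}

In this section $\iota$ need not be constant.

\begin{proposition}\label{inverse}
There is an absolute integer $\ell$ with the following property. Suppose either that $\iota$ is constant and $S=\infty$, or that $S<\infty$ and $r$ is small enough in terms of $S$. For smooth $(\Phi,g,\omega)$ in a $C^\ell$-neighborhood of $(\Id,G_0,1+K\rho)$, the operator $M$ has a linear right inverse $\mathcal R$ on $\mathcal Y$ such that, for all integers $0\le s\le S$,
\begin{equation}\label{tame}
\|\mathcal R\mathbf h\|_{C^s}\le C_s\big(\|\mathbf h\|_{C^{s+\ell}}+\|(\Phi,g,\omega)\|_{C^{s+\ell}}\|\mathbf h\|_{C^\ell}\big).
\end{equation}
If $\iota$ is constant, $\mathcal R$ is a smooth tame family.
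\end{proposition}

After subtracting $\mathcal Kh$ from $\xi$, we may assume that the datum is $(0,q)$. The homotopy formula for $(y,t)\mapsto(ay,t)$ gives a one-form $\beta$ with $\curl\beta=q$, depending tamely on $q$. We must then solve
\begin{equation}\label{red}
\Div\xi=0,\qquad(\Id-\av)\curl(G[b,\xi]-\beta)=[j,\xi],\qquad\av\xi=0 .
\end{equation}
As in~\cite{EPP}, we avoid boundary conditions by extending the cross-section. We extend it to the plane and solve first for the part of $\xi$ transverse to~$V$.

\subsection{The variational problem}

Call a vector field $\eta$ \emph{planar} if $dt(\eta)=0$. For such a field put
\[
v=[V,\eta],\qquad\sd=\Div\eta,\qquad f=y\cdot\eta,\qquad\DD\eta=(v,\sd,f)\in\R^4 .
\]
The field $v$ is planar, and
\begin{equation}\label{ids}
\Div v=V\sd,\qquad y\cdot v=Vf,\qquad[X,\eta]=\sd\,Jy-J\nabla f .
\end{equation}
Here and below, $\nabla$ is the gradient in $y$, and $\eta_1\times\eta_2=J\eta_1\cdot\eta_2$ for planar fields.

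We seek $\xi=\eta+\zeta V$ with $\av\eta=0$ and $\av\zeta=0$. It is divergence-free exactly when $V\zeta=-\sd$. In that case
\begin{align*}
[b,\xi]&=w:=[b,\eta]-\sd\,b=\omega v-(\omega'f+\omega\sd)V,\\
[j,\xi]&=[j,\eta]-(\alpha\omega\sd+\gamma X\zeta)V .
\end{align*}
Thus~\eqref{red} is equivalent to
\begin{equation}\label{red2}
V\zeta=-\sd,\qquad E=-\gamma(X\zeta)V,
\end{equation}
where
\[
E:=(\Id-\av)\curl(Gw-\beta)-[j,\eta]+\alpha\omega\sd\,V
\]
depends only on $\eta$. In what follows, a tilde marks the quantities associated with a test field~$\tilde\eta$.

\begin{lemma}\label{form}
Let $\tilde\eta$ be planar, with $\av\tilde\eta=0$ and support in the interior of $\TT_r$. Put $\mathsf c=\alpha\omega^2$. Then
\begin{multline}\label{formeq}
-\int\sigma(\tilde\eta,E)=\int\Big(G(w,\tilde w)+\gamma f\,dt(\tilde w)+\gamma\tilde f\,dt(w)+\gamma\omega'f\tilde f\Big)\\
+\int\mathsf c\,\tilde\eta\times v-\int\beta(\tilde w).
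\end{multline}
\end{lemma}

\begin{proof}
We have $d(i_{\tilde\eta}\sigma)=\mathcal L_{\tilde\eta}\sigma=-i_{\tilde w}\mu$, and $i_{\tilde\eta}\sigma$ has zero average. So the curl term of $E$ contributes $\int(Gw-\beta)(\tilde w)$ to the left-hand side.

Next, $\sigma(\tilde\eta,V)=0$, and $\sigma(\tilde\eta,Z)=\omega\,\tilde\eta\times Z$ for planar $Z$. Modulo $V$, we have $[j,\eta]=\alpha\omega v-\gamma[X,\eta]+\gamma'fX$. Using~\eqref{ids} and integrating by parts,
\begin{align*}
\int\sigma(\tilde\eta,[j,\eta])&=\int\Big(\mathsf c\,\tilde\eta\times v+\gamma\omega(\tilde\eta\cdot\nabla f-\sd\tilde f)+\gamma'\omega f\tilde f\Big)\\
&=\int\Big(\mathsf c\,\tilde\eta\times v-\gamma\omega(f\tilde\sd+\sd\tilde f)-\gamma\omega'f\tilde f\Big).
\end{align*}
Now substitute $\omega\sd=-dt(w)-\omega'f$, and likewise for $\tilde\sd$.
\end{proof}

The map $(v,\sd,f)\mapsto(w,f)$ is a pointwise isomorphism. The first integrand on the right of~\eqref{formeq} is therefore $\mathsf A\DD\eta\cdot\DD\tilde\eta$ for a symmetric matrix function $\mathsf A$, which is positive definite wherever~\eqref{well} holds. In particular this is true of the reference matrix $\mathsf A_0$ on $\TT_{2r}$.

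We extend everything to $\R^2\times\T$. Fix a radial cutoff $0\le\chi\le1$, equal to $1$ for $|y|\le1$ and supported in $|y|<2$, and let $\chi_r=\chi(\cdot/r)$. Let $\operatorname{Ext}$ be a fixed linear extension operator from $\TT_r$, bounded in every $C^s$ and with values supported in $\TT_{2r}$. Replace $\iota$, $\mathsf A$, $\mathsf c$ by
\[
\iota_0+\chi_r(\iota-\iota_0),\qquad\chi_r\mathsf A_0+(1-\chi_r)\Id+\operatorname{Ext}(\mathsf A-\mathsf A_0),\qquad\av\operatorname{Ext}\mathsf c .
\]
Then $\|\nabla\iota\|_\infty\le Cr$. Also extend the last term of~\eqref{formeq}, writing $\beta(\tilde w)=H\cdot\DD\tilde\eta$ with $H$ compactly supported.

It remains to express the term containing $\mathsf c$ through $\DD\eta$ and $\DD\tilde\eta$. Let $\av_X$ be the average over rotations. Let $X^{-1}$ and $\partial_t^{-1}$ be the inverses of the Lie derivatives along $X$ and $\partial_t$, extended by zero on their kernels. All three operators are integrals of the corresponding flows against bounded weights. They are thus bounded on every Sobolev space and commute with $\Lambda=1-\Delta_y-\partial_t^2$ and with radial functions. Since $v=\partial_t\eta+\iota[X,\eta]-\iota'fJy$, identity~\eqref{ids} gives, when $\av\eta=0$,
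\begin{equation}\label{rec}
\eta=-J\nabla X^{-1}f+(X^{-1}\sd)\,Jy+\partial_t^{-1}\av_X(v+\iota'fJy).
\end{equation}
Insert this formula for $\tilde\eta$ in $\int\mathsf c\,\tilde\eta\times v$. By~\eqref{ids}, $\Div(\mathsf cv)=V(\mathsf c\sd+\mathsf c'f)$, so the first term contributes
\[
\int\mathsf c\,v\cdot\nabla X^{-1}\tilde f=\int(\mathsf c\sd+\mathsf c'f)\,X^{-1}V\tilde f,\qquad\text{where }V\tilde f=y\cdot\tilde v .
\]
Altogether,
\begin{multline*}
\int\mathsf c\,\tilde\eta\times v=\int\Big(\sd\,X^{-1}(\mathsf c\,y\cdot\tilde v)+f\,X^{-1}(\nabla\mathsf c\cdot\tilde v)-\mathsf c\,(y\cdot v)\,X^{-1}\tilde\sd\\
+\mathsf c\,\big(\partial_t^{-1}\av_X(\tilde v+\iota'\tilde fJy)\big)\times v\Big)=:\langle\mathsf C\DD\eta,\DD\tilde\eta\rangle_{L^2}.
\end{multline*}
The operator $\mathsf C$ is built from compactly supported multipliers and bounded operators commuting with $\Lambda$. Its $L^2$ norm is at most $C\|\mathsf c\|_{C^1}$, and $\mathsf c=0$ at the reference point. On a small enough neighborhood of that point, $\mathsf B=\mathsf A+\mathsf C$ therefore satisfies
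\begin{equation}\label{coer}
\langle\mathsf Bz,z\rangle\ge c_0\|z\|^2,\qquad\|\mathsf Bz\|\le C_0\|z\|\qquad\text{for all }z\in L^2(\R^2\times\T,\R^4),
\end{equation}
with $c_0,C_0>0$ independent of small $r$. Unlabelled norms are those of $L^2$.

Let $\mathcal H$ be the closure in $L^2$ of the set of $\DD\eta$, where $\eta$ is a planar Schwartz field with $\av\eta=0$. This space depends only on $\iota$. By the Lax--Milgram theorem there is a unique $z\in\mathcal H$ such that
\begin{equation}\label{weak}
\langle\mathsf Bz-H,\tilde z\rangle=0\qquad\text{for all }\tilde z\in\mathcal H,
\end{equation}
and $\|z\|\le\|H\|/c_0$.

\subsection{Regularity and proof of Proposition~\ref{inverse}}

We show that functions of $\Lambda$ almost preserve $\mathcal H$. Let $n=n(\Lambda)$ be a Fourier multiplier with symbol of order zero, and let $\dot n=(dn/d\Lambda)(\Lambda)$. It commutes with $\Div$, $\av$ and $[\partial_t+\iota_0X,\,\cdot\,]$, and the Fourier transform gives
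\[
y\cdot n\eta=nf+2\dot n\sd .
\]
With $\bar\iota=\iota-\iota_0$ we have $v=[\partial_t+\iota_0X,\eta]+\bar\iota\,(\sd Jy-J\nabla f)-\iota'fJy$. Hence $\DD(n\eta)=(n+E_n)\DD\eta$, where $E_n(v,\sd,f)=(v_n,0,2\dot n\sd)$ and
\[
v_n=[n,\bar\iota]J\nabla f-[n,\bar\iota Jy]\sd+[n,\iota'Jy]f-2\big(\bar\iota J\nabla+\iota'Jy\big)\dot n\sd .
\]
The operator $n+E_n$ is bounded on $L^2$, so it maps $\mathcal H$ to itself. Only the first term of $v_n$ has the same order as $n$, and it vanishes when $\iota$ is constant.

Take $n=m^2$ with $m=\Lambda^{s/2}(1+\epsilon\Lambda)^{-s/2}$, where $s\ge1$ is an integer and $0<\epsilon\le1$. The symbol of $m$ satisfies $|\partial^am|\le C_{s,a}\,m\,\Lambda^{-|a|/2}$ uniformly in $\epsilon$. The principal part of $[n,\bar\iota]$ is $-i\nabla\iota\cdot\nabla n$, so the symbolic calculus gives
\begin{equation}\label{comm}
\|m^{-1}E_nz\|\le C_s^0\|\nabla\iota\|_\infty\|mz\|+C_s\|z\|_{H^{s-1}},\qquad\|[m,\mathsf B]z\|\le C_{s,\mathsf B}\|z\|_{H^{s-1}},
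\end{equation}
uniformly in $\epsilon$. The constant $C_s^0$ depends only on $s$. Testing~\eqref{weak} with $(n+E_n)z$ yields
\[
\big\langle\mathsf Bmz+[m,\mathsf B]z-mH,\ mz+m^{-1}E_nz\big\rangle=0 .
\]
Suppose that $C_0C_s^0\|\nabla\iota\|_\infty\le c_0/2$. This holds for all $s$ if $\iota$ is constant, and for any given finite range of $s$ if $r$ is small. Then~\eqref{coer} and~\eqref{comm} imply
\begin{equation}\label{apr}
\|mz\|\le C_s\big(\|mH\|+\|[m,\mathsf B]z\|+\|z\|_{H^{s-1}}\big).
\end{equation}
Letting $\epsilon\to0$, we obtain by induction that $z\in H^s$ throughout this range.

For even $s$, the limit $m=\Lambda^{s/2}$ is a differential operator. Let $|\mathsf B|_s$ be one plus the $C^s$ norm of the multipliers occurring in $\mathsf B$. The Leibniz rule and interpolation give
\[
\|[\Lambda^{s/2},\mathsf B]z\|\le C_s\big(|\mathsf B|_1\|z\|_{H^{s-1}}+|\mathsf B|_s\|z\|\big).
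\]
The quantity $|\mathsf B|_1$ is bounded on our neighborhood. Interpolating $\|z\|_{H^{s-1}}$ between $H^s$ and $L^2$ in~\eqref{apr}, we conclude that
\begin{equation}\label{zest}
\|z\|_{H^s}\le C_s\big(\|H\|_{H^s}+|\mathsf B|_s\|H\|\big).
\end{equation}
The difference of the solutions for $(\mathsf B,H)$ and $(\mathsf B_1,H_1)$ solves~\eqref{weak} with datum $H-H_1-(\mathsf B-\mathsf B_1)z_1$. When $\iota$ is constant, repeated use of~\eqref{zest} therefore shows that $z$ is a smooth tame function of $(\mathsf B,H)$.

We now recover $\xi$. Define $\eta$ by applying the right-hand side of~\eqref{rec} to $z$. That formula and $\DD$ are continuous on distributions, and $z\in\mathcal H$. Hence $\DD\eta=z$ and $\av\eta=0$. By~\eqref{weak} and Lemma~\ref{form}, $\int\sigma(\tilde\eta,E)=0$ for all test fields with zero average. Since $\av E=0$, the same holds for all planar test fields. So $E=\nu V$ on $\TT_r$, with $\av\nu=0$.

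Taking the divergence in the definition of $E$ gives
\[
V\nu=-j(\sd)+\alpha\omega V\sd=\gamma X\sd .
\]
Applying $\av_X$, we get $\partial_t\av_X\nu=0$, and thus $\av_X\nu=0$. Therefore
\[
\zeta=-\gamma^{-1}X^{-1}\nu-\partial_t^{-1}\av_X\sd
\]
satisfies $-\gamma X\zeta=\nu$ and $V\zeta=-(\Id-\av_X)\sd-\av_X\sd=-\sd$. This is~\eqref{red2}, so $\xi=\eta+\zeta V$ solves~\eqref{red}. Each step is tame with a fixed loss of derivatives, and~\eqref{tame} follows from~\eqref{zest} and Sobolev embedding. \qed

\section{The energy inequality}\label{energy}

The next result is independent of the construction above. For a $C^2$ diffeomorphism $\varphi$ of $\TT_r$ isotopic to the identity, we use a hat for push-forward of functions and forms, and define $\hat b$ by $i_{\hat b}\mu=\hat\sigma$. Put
\[
w=\hat b-b,\qquad\delta=\hat\rho-\rho,\qquad W(\varphi)=\int_{\TT_r}\Big(\tfrac12G(\hat b,\hat b)-p(\hat\rho)\Big)\mu .
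\]

\begin{proposition}\label{ineq}
Let $G$ be a $C^1$ balanced metric near the axis, with $\alpha\in C^1$ and $\gamma\in C^0$ as functions of $\rho$. Suppose that~\eqref{well} holds along the axis. Then there are $r_1,c>0$ such that, for all $r\le r_1$ and all $\varphi$ as above,
\[
W(\varphi)-W(\Id)\ge c\big(\|w\|^2+\|\delta\|^2\big),
\]
where the norms are those of $L^2(\TT_r,G)$. The constants $r_1$ and $c$ can be kept fixed under small perturbations of the data in these classes.
\end{proposition}

\begin{proof}
Constants $C$ do not depend on $r$ or $\varphi$. For any radial function $F$, the two-forms $F(\rho)\sigma$ and $F(\hat\rho)\hat\sigma$ are closed and pull back to zero on the boundary. Their wedge products with exact one-forms therefore integrate to zero. As $\widehat{dt}-dt$ is exact, this gives
\[
\int F(\hat\rho)\,dt(\hat b)=\int F(\hat\rho)\,\widehat{dt}(\hat b)=\int F(\rho)\,dt(b).
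\]
In particular,
\begin{equation}\label{cas}
\int F(\rho)\,dt(w)=\int\big(F(\rho)-F(\hat\rho)\big)\,dt(\hat b),\qquad dt(\hat b)=\omega(\rho)+dt(w).
\end{equation}

\emph{Step 1: a potential for $w$.} Define
\[
\psi=\int_0^\rho\omega,\qquad e=\int_0^\rho\psi\iota',\qquad\lambda=\psi\,(d\theta-\iota\,dt),\qquad\mathbf A=\lambda+e\,dt .
\]
These objects are smooth at the axis, and
\[
d\mathbf A=\sigma,\qquad\lambda(b)=0,\qquad|\lambda|\le Cr,\qquad|e'|\le Cr^2 .
\]
The restriction of $\mathbf A$ to the boundary is closed, and $\varphi$ restricts to a map isotopic to the identity there. So the restriction of $\hat{\mathbf A}-\mathbf A$ is exact. By solving a Dirichlet problem for the metric $|dy|^2+dt^2$, we find a function $\phi$ such that $\mathfrak a=\hat{\mathbf A}-\mathbf A-d\phi$ is coclosed and has zero tangential trace. Also $d\mathfrak a=i_w\mu$.

In that metric the boundary has mean curvature $1/r$, and Gaffney's identity reads
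\[
\int|d\mathfrak a|^2=\int|\nabla\mathfrak a|^2+\frac1r\int_{\partial\TT_r}|\mathfrak a|^2 .
\]
By Friedrichs' inequality on each disk, the right-hand side is at least $C^{-1}r^{-2}\int|\mathfrak a|^2$. Hence
\begin{equation}\label{poinc}
\|\mathfrak a\|\le Cr\|w\| .
\end{equation}
Put $\mathcal I(F)=\int F(\rho)\,\mathfrak a(b)$ and $N=\int_0^\rho\gamma$. For any $C^1$ one-form $a$, Stokes' theorem gives $\int a(w)=\int da\wedge\mathfrak a$. Applying this to $Gb-N\,dt$, whose differential is $\alpha\sigma$, we obtain
\begin{equation}\label{split}
W(\varphi)-W(\Id)=\tfrac12\|w\|^2+\Big\{\int N(\rho)\,dt(w)-\int\big(p(\hat\rho)-p(\rho)\big)\Big\}+\mathcal I(\alpha).
\end{equation}

\emph{Step 2: the pressure.} By~\eqref{cas} and $p'=-\gamma\omega$, the expression in braces equals
\[
\int_{\TT_r}\int_\rho^{\hat\rho}\gamma(a)\big(\omega(a)-\omega(\rho)\big)\,da-\int_{\TT_r}\big(N(\hat\rho)-N(\rho)\big)\,dt(w).
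\]
It is therefore at least
\begin{equation}\label{press}
\tfrac12(\min\gamma)(\min\omega')\,\|\delta\|^2-(\max\gamma)(\max|dt|_G)\,\|\delta\|\,\|w\|,
\end{equation}
where the extrema are taken over $\TT_r$.

\emph{Step 3: the parallel current.} We claim that
\begin{equation}\label{curr}
|\mathcal I(\alpha)|\le Cr\big(\|w\|^2+\|\delta\|^2\big).
\end{equation}
Regard radial functions as functions of $\psi$, and let $F(\psi)=\int_0^1a\,\alpha(a\psi)\,da$. Then $F\in C^1$ and $\alpha=F+(\psi F)_\psi$. Let $n=\int_0^\rho Fe'$. Since $d\psi\wedge\lambda=\psi\sigma$ and $d\lambda=\sigma-de\wedge dt$, we have $d(F\lambda+n\,dt)=(\psi F)_\psi\,\sigma$. Stokes' theorem and~\eqref{cas} give
\begin{equation}\label{c1}
\mathcal I\big((\psi F)_\psi\big)=\int F(\rho)\,\lambda(w)+\int\big(n(\rho)-n(\hat\rho)\big)\,dt(\hat b).
\end{equation}
On the other hand, $\hat\lambda(\hat b)=0$ and $\lambda(\hat b)=\lambda(w)$. Discarding the exact forms $d\phi$ and $\widehat{dt}-dt$ as above, we find
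\begin{equation}\label{c2}
\int F(\hat\rho)\,\mathfrak a(\hat b)=-\int F(\hat\rho)\,\lambda(w)+\int F(\hat\rho)\big(e(\hat\rho)-e(\rho)\big)\,dt(\hat b).
\end{equation}
Moreover, trivially,
\begin{equation}\label{c3}
\mathcal I(F)=\int F(\hat\rho)\,\mathfrak a(\hat b)+\int\big(F(\rho)-F(\hat\rho)\big)\,\mathfrak a(b)-\int F(\hat\rho)\,\mathfrak a(w).
\end{equation}
Adding~\eqref{c1} and~\eqref{c3} and using~\eqref{c2}, we arrive at the exact identity
\[
\mathcal I(\alpha)=\int\big(F(\rho)-F(\hat\rho)\big)\big(\mathfrak a(b)+\lambda(w)\big)-\int F(\hat\rho)\,\mathfrak a(w)+\int\Theta\,\big(\omega(\rho)+dt(w)\big),
\]
where
\[
\Theta=\int_\rho^{\hat\rho}\big(F(\hat\rho)-F(a)\big)\,e'(a)\,da .
\]
Now $|F(\rho)-F(\hat\rho)|\le C|\delta|$ and $|\Theta|\le Cr^2\delta^2$. Also $|\delta|\le r^2$, because both $\rho$ and $\hat\rho$ take values in $[0,r^2/2]$. Together with~\eqref{poinc} and $|\lambda|\le Cr$, this proves~\eqref{curr}.

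\emph{Step 4: conclusion.} By \eqref{split}, \eqref{press} and~\eqref{curr}, $W(\varphi)-W(\Id)$ is bounded below by a quadratic form in $(\|w\|,\|\delta\|)$. As $r\to0$, its coefficients tend to those of
\[
\tfrac12\|w\|^2-\gamma(0)\Big(\max_{y=0}|dt|_G\Big)\|w\|\,\|\delta\|+\tfrac12\gamma(0)\,\omega'(0)\,\|\delta\|^2 .
\]
This form is positive definite by~\eqref{well}.
\end{proof}

\section{Proof of the main theorem}\label{proof}

Let $\iota$ be constant, and take $K$, $r$, $\Phi_0$ and $G_0$ from Proposition~\ref{propref}. For small $\varepsilon>0$ put
\begin{equation}\label{geps}
g_\varepsilon=G_0+\chi(y/\varepsilon)\,\big(\Phi_0^*\gE-G_0\big).
\end{equation}
This metric equals $\Phi_0^*\gE$ on $\TT_\varepsilon$. By flatness, $g_\varepsilon-G_0=O(\varepsilon^\infty)$ in every $C^s$ norm, meaning that it is $O(\varepsilon^N)$ for every $N$.

Proposition~\ref{persist} gives a map $\Phi_\varepsilon$ such that $G_\varepsilon=\Phi_\varepsilon^*g_\varepsilon$ is balanced. The tame estimate for the derivative of the solution map shows that $\Phi_\varepsilon-\Id=O(\varepsilon^\infty)$ in every $C^s$. For small $\varepsilon$, the map $\Phi_\varepsilon$ is therefore an embedding isotopic to the inclusion, and it sends $\TT_{\varepsilon/2}$ into $\TT_\varepsilon$. It follows that $\Psi=\Phi_0\circ\Phi_\varepsilon$ satisfies
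\[
\Psi^*\gE=G_\varepsilon\qquad\text{on }\TT_{\varepsilon/2}.
\]
As $\varepsilon\to0$ we have $G_\varepsilon\to G_0$ and $\gamma\to1$, so~\eqref{well} holds for $G_\varepsilon$. Fix such an $\varepsilon$, and then a radius $r_2\le\varepsilon/2$ to which Proposition~\ref{ineq} applies. Define
\[
\overline\Omega=\Psi(\TT_{r_2}),\qquad B=\Psi_*b,\qquad P\circ\Psi=\int_\rho^{r_2^2/2}\gamma\omega .
\]
By~\eqref{bal}, the pair $(B,P)$ solves~\eqref{mhs}, and $B$ does not vanish.

Assertion (i) holds because $\gamma\omega>0$ and $\Psi$ is close to $\Phi_0$. Assertion (ii) follows from the form of $b$ and Proposition~\ref{propref}(i), since $\Psi$ preserves volume. Assertion (iii) is Proposition~\ref{ineq} applied to $\Psi^{-1}\circ\varphi\circ\Psi$, combined with $|p(\hat\rho)-p(\rho)|\le C|\delta|$. This proves Theorem~\ref{main} for constant $\iota$.

\begin{proof}[Proof of Corollary~\ref{cor1}]
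If $\varphi$ preserves volume, then $\int P_\varphi=\int P$, so (i) follows from~\eqref{gap}. In (ii), the field $B(t)$ is transported by the flow of $U$ and so stays in the class of (i). The total energy does not increase, and~\eqref{gap} gives the claim.

For (iii), write $\mathcal J=\det D\varphi$. The internal energy is $\int P\mathcal J^{1-q}/(q-1)$. By convexity in $\mathcal J$ and $P\ge0$, its increment is at least
\[
-\int P(\mathcal J-1)=-\int(P_\varphi-P).
\]
The increment of the compressible energy is therefore at least the left-hand side of~\eqref{gap}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Choose a representative $\Gamma$ of the knot type whose isometry group is trivial, for instance one of the axes in~\cite[Section~7]{EPP}. All closed curves near $\Gamma$ also have trivial isometry group. Indeed, if $\Gamma_n\to\Gamma$, then the isometries of $\Gamma_n$ range in a fixed compact set and accumulate only at the identity, and a Lie group has no small nontrivial subgroups. An isometry that preserves an equilibrium, up to the sign of $B$, preserves $P$ and hence the axis. So it is the identity.

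Now fix a small $\varepsilon$ and apply Proposition~\ref{persist} to $(g_\varepsilon,\omega_a)$, where $\omega_a=1+K\rho+a\rho^2$. For small $|a|$, the argument above works with one radius $r_2$ and gives a smooth family on the fixed source $\TT_{r_2}$. An equivalence maps pressure tori to pressure tori. It multiplies the enclosed volume $4\pi^2\rho$ by one constant and the toroidal frequency $\omega_a$ by another. It therefore preserves the value of $\omega_a\omega_a''/(\omega_a')^2$ on the axis, which is $2a/K^2$.
\end{proof}

\section{Equilibria with nonconstant rotational transform}\label{shear}

Propositions~\ref{propref}, \ref{inverse} and~\ref{ineq} were proved for general $\iota$. Only Proposition~\ref{persist} has to be replaced, because~\eqref{tame} now holds in a finite range. We use the finite iteration from the end of~\cite[Section~8]{EPP}, and include it for completeness.

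Let $k<\infty$. Write $|\cdot|_i$ for the norm of $C^{k+6+i\ell_1}(\TT_r)$, where $\ell_1=\ell+2$ and we may assume $\ell\geq 2$. Fix $S=k+6+80\ell_1$, and then $r$ so that Proposition~\ref{inverse} applies. With $g_\varepsilon$ as in~\eqref{geps}, put
\[
\mathsf F(u)=\mathcal F(\Id+u,g_\varepsilon,1+K\rho),\qquad Q_u=D(\Id+u)\circ\mathcal R .
\]
By~\eqref{linid} and~\eqref{tame}, the following estimates hold for $i\le79$ on a small $|\cdot|_1$-ball, uniformly for small $\varepsilon$:
\begin{gather*}
|\mathsf F(u)|_i\lesssim1+|u|_{i+1},\qquad|Q_u\mathbf h|_i\lesssim|\mathbf h|_{i+1}+|u|_{i+1}|\mathbf h|_1,\qquad|D\mathsf F(u)v|_0\lesssim|v|_1,\\
|\mathsf F(u+v)-\mathsf F(u)-D\mathsf F(u)v|_0\lesssim|v|_1^2,\qquad|D\mathsf F(u)Q_u\mathbf h-\mathbf h|_0\lesssim|\mathsf F(u)|_1|\mathbf h|_1 .
\end{gather*}
Take smoothing operators $\mathcal S_N$ such that $|\mathcal S_Nv|_i\lesssim N^{i-i'}|v|_{i'}$ and $|v-\mathcal S_Nv|_{i'}\lesssim N^{i'-i}|v|_i$ for $i'\le i$. Starting from $u_0=0$, define
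\[
u_{n+1}=u_n-\mathcal S_{N_n}Q_{u_n}\mathsf F(u_n),\qquad N_{n+1}=N_n^{3/2}.
\]
We claim that if $N_0$ is large and $|\mathsf F(0)|_0\le N_0^{-16}$, then
\[
|\mathsf F(u_n)|_0\le N_n^{-16},\qquad|u_n|_{80}\le N_n^{44}\qquad\text{for all }n .
\]

Assume these bounds at step $n$ and write $N=N_n$. Interpolation between levels $0$ and $79$ gives $|\mathsf F(u_n)|_1\lesssim N^{-15}$, so $|u_{n+1}-u_n|_i\lesssim N^{i-15}$. Thus the iterates stay in the ball, and $|u_{n+1}|_{80}\le N^{66}=N_{n+1}^{44}$. The new residual consists of three terms:
\begin{itemize}
\item the defect of the inverse, which is $O(N^{-30})$;
\item the smoothing error, which is $O(N^{-77}|Q_{u_n}\mathsf F(u_n)|_{78})=O(N^{-33})$;
\item the Taylor remainder, which is $O(N^{-28})$.
\end{itemize}
Their sum is at most $N^{-24}=N_{n+1}^{-16}$, and the claim follows.

The iterates converge in $|\cdot|_1$ to a zero $u$ of $\mathsf F$, with $|u|_1\lesssim N_0^{-14}$. Since $\mathsf F(0)=O(\varepsilon^\infty)$, we may take $N_0=\varepsilon^{-1}$. We obtain $\Phi_\varepsilon=\Id+O(\varepsilon^{14})$ in $C^{k+6}$ such that $\Phi_\varepsilon^*g_\varepsilon$ is balanced. The current is of class $C^{k+4}$, so $\alpha$ and $\gamma$ are $C^1$ functions of $\rho$, and $\gamma\to1$ as $\varepsilon\to0$. The argument of Section~\ref{proof} now applies unchanged and completes the proof of Theorem~\ref{main}. \qed

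\end{document}
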